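\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\P{\mathrm P}\def\E{\mathrm E}\def\PN{\mathbb P_N}
\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}\def\tr{\operatorname{tr}}
\def\Id{\mathrm{Id}}\def\tO{\widetilde O}\def\T{^\top}\def\bZ{\mathbf Z}
\def\cI{\mathcal I}\def\cG{\mathcal G}\def\cR{\mathcal R}\def\cB{\mathcal B}\def\cW{\mathcal W_2}
\def\ind{\mathbf 1}
\allowdisplaybreaks

\begin{document}
\title{On propensity score matching with a diverging number of covariates}
\author{Claude}
\date{Autonomous unpublished manuscript}
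\maketitle

\begin{abstract}
We determine how many covariates propensity score matching can accommodate. The estimator is the ordinary one: a logistic regression on $k$ covariates is fitted to $N$ observations, and the same observations are matched on the fitted score. Weighting by this score has a bias of order $k/N$, and so does matching on a score fitted to a separate sample. In-sample matching can do much better, because two biases of that order cancel. For a class of log-concave designs, and with no parametric outcome model, we show that the Abadie--Imbens normal limit holds up to $k=N^{3/4-\epsilon}$ whenever the covariate means are nearly linear in the true log-odds. For Gaussian covariates the bias is of order $(k/N)^3$, and the limit holds for $k=o(N^{5/6})$. The exponents $3/4$ and $5/6$ are sharp, and without linearity the sharp exponent is $1/2$. The number of matches may be fixed or diverging.
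\end{abstract}

\section{Introduction}

Let $W\in\{0,1\}$ be a treatment, $X\in\mathbb R^k$ a vector of covariates, and $Y(0),Y(1)$ the potential outcomes. From $N$ independent copies of $(X,W,Y)$, with $Y=Y(W)$, we wish to infer the average treatment effect
\[
\tau:=\E[Y(1)-Y(0)].
\]

\citet{RR83} introduced the propensity score so that matching could cope with many covariates, and users are advised to include covariates generously \citep{RT96}. However, the limit theory of \citet{AI16}, and its extension by \citet{HH24} to a diverging number $M$ of matches, hold $k$ fixed. They do not say how much dimension reduction the method really provides.

The natural guess is that matching fails at $k\asymp\sqrt N$. At that point the fitted score stops converging faster than $N^{-1/4}$, and inverse probability weighting is known to break down \citep{SMDW23}. The guess is correct in the worst case, but it is wrong for the standard models of high-dimensional covariates.

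\begin{theorem}[Main theorem, informal]
Let $\hat\tau$ be the $M$-nearest neighbor matching estimator based on the in-sample logistic maximum likelihood estimator. For strongly log-concave covariates and smooth but otherwise arbitrary outcome regressions, $\sqrt N(\hat\tau-\tau)$ is asymptotically normal, with the variance of \citet{AI16}, in the following ranges:
\begin{enumerate}
\item[(i)] $k=o(N^{1/2})$, in general (Theorem~\ref{thm:1});
\item[(ii)] $k\le N^{3/4-\epsilon}$, if the mean of $X$ given the true log-odds is nearly linear, as it is for independent covariates with coefficients of comparable size (Corollary~\ref{cor:1});
\item[(iii)] $k=o(N^{5/6})$, if $X$ is Gaussian (Theorem~\ref{thm:2}).
\end{enumerate}
None of the three exponents can be increased (Remark~\ref{rem:sharp}). The variance can be estimated consistently (Theorem~\ref{thm:var}). Weighting and sample splitting fail beyond $N^{1/2}$ even for Gaussian $X$ (Proposition~\ref{prop:other}).
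\end{theorem}

The gain comes from overfitting. Here is an informal account, which the proofs do not use. The fitted log-odds of a unit is its leave-one-out value plus about $\lambda$ times its residual, where $\lambda\asymp k/N$. So in a matched pair the treated unit has the lower leave-one-out score, by about $\lambda$. On the other hand, the leave-one-out score contains noise of variance about $\lambda$. At a given value of that score, treated units therefore have the higher true log-odds, again by about $\lambda$. The two effects cancel. Sample splitting removes the first and keeps the second.

\subsection{Related literature}

The limit theory of nearest neighbor matching is due to \citet{AI06,AI16}. \citet{HH24} let $M$ diverge, and \citet{GHL26} treat quantile effects. The results on estimated scores in these papers use Le Cam's third lemma and a discretized first step, which requires a fixed dimension. \citet{RT92} study matching on an estimated linear score for normal covariates. \citet{Ha23} bounds the within-pair errors of an estimated index when $k$ grows, in order to choose calipers. We know of no earlier limit distribution for propensity score matching with $k\gg\sqrt N$.

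The closest result is that of \citet{SMDW23}. Under weaker conditions on $X$ than ours, they show that weighting by a fitted logistic score works for $k$ up to about $N^{1/2}$, and they construct a debiased version that works up to about $N^{2/3}$. In cases (ii) and (iii), matching passes both thresholds with no correction. Biases of order $k/N$ in smooth estimators go back to \citet{Po88} and \citet{CJM19}, and higher-order corrections are developed by \citet{LMNR17}. For $k$ proportional to $N$, \citet{SC19} describe the logistic fit, and \citet{JMSS22} and \citet{CW23} study treatment effects with linear outcome regressions. Approximate linearity of conditional means in high dimensions was established by \citet{HL93}.

Our proof conditions on the fitted coefficients, the fitted scores and the treatments, which together determine the matches. Conditioning on the logistic fit is an idea of \citet{Ro84}. We compute the conditional law of the covariates by a formula of Kac--Rice type \citep{AW09}; \citet{MBB20} used such formulas for the critical points of empirical risks. The sizes of the matching weights are controlled by a switching argument, a device from random graph theory \citep{Wo99}. The leave-one-out and Taylor expansions of Lemma~\ref{lem:fit} are of a standard kind; compare \citet{SMDW23}.

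\subsection{Notation and setup}

All distributions may depend on $N$. Put $F(t)=e^t/(1+e^t)$ and $f=F'$. We assume that
\[
p:=\P(W=1\mid X)=F(\eta),
\]
where $\eta$ is an unknown nonconstant affine function of $X$. Write $p_1=p$ and $p_0=1-p$.

The estimator is invariant under invertible affine maps of $X$. For the analysis we therefore choose coordinates in which
\[
X=(\eta,Z),\qquad Z\in\mathbb R^d,\quad d=k-1,\qquad \E Z=0,\quad \Cov(Z)=\Id,\quad \Cov(Z,\eta)=0 .
\]
With $\bar X=(1,X\T)\T$, the true coefficient vector is $\theta^*=(0,1,0)$. Define
\[
\cI=\E[f(\eta)\bar X\bar X\T],\qquad \bar f=\E f(\eta),\qquad \kappa=k/N,\qquad \lambda=\kappa/\bar f .
\]
Let $\mu_w(X)$ and $\sigma_w^2(X)$ be the mean and variance of $Y(w)$ given $X$. Let $\bar\mu_w(\eta)$ and $\bar\sigma^2_w(\eta)$ be its mean and variance given $\eta$. Inside an expectation, a function of one real variable is evaluated at $\eta$. We write $\Pi$ for the projection onto the affine functions of $X$ in the inner product $\E[fh_1h_2]$, and $h^\perp=h-\Pi h$.

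The letter $C$ denotes constants that do not depend on $N$, and $\PN$ is the sample average. A quantity is $\tO(a_N)$ if, for every $\epsilon>0$, its norm is at most $N^\epsilon a_N$ with probability tending to one. Such bounds are uniform in the unit index $i$.

\section{Propensity score matching}

Let $\hat\theta=(\hat a,\hat b,\hat\beta)$ be the maximum likelihood estimator in the logistic regression of $W$ on $\bar X$. The fitted log-odds, fitted scores and residuals are
\[
t_i=\bar X_i\T\hat\theta,\qquad \hat p_i=F(t_i),\qquad r_i=W_i-\hat p_i .
\]
Let $\mathcal J_M(i)$ consist of the $M$ units of the opposite arm whose fitted scores are closest to $\hat p_i$. Let $K_M(i)$ be the number of times unit $i$ is used as a match, and put $\omega_i=1+K_M(i)/M$. The estimator is
\[
\hat\tau=\frac1N\sum_{i=1}^N(2W_i-1)\Big(Y_i-\frac1M\sum_{j\in\mathcal J_M(i)}Y_j\Big)=\frac1N\sum_{i=1}^N(2W_i-1)\,\omega_iY_i .
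\]
No discretization or sample splitting is involved. The estimator may be defined arbitrarily when $\hat\theta$ does not exist, an event whose probability tends to zero. All results and proofs also apply to matching on $t_i$ instead of $\hat p_i$.

\section{Theory}

\begin{assumption}\label{a:1}
The observations are independent and identically distributed, and $(Y(0),Y(1))$ is independent of $W$ given $X$.
\end{assumption}

\begin{assumption}\label{a:2}
The vector $X=(\eta,Z)$ has a smooth density $e^{-V}$ with $C^{-1}\Id\preceq\nabla^2V\preceq C\,\Id$. Moreover $|\E\eta|\le C$, and $|\partial_\eta^jV|\le C_j$ for each $j\ge3$.
\end{assumption}

\begin{assumption}\label{a:3}
For $w=0,1$, we have $|\mu_w(\E X)|+|\nabla\mu_w|+\|\nabla^2\mu_w\|_{\rm op}+|\nabla\sigma_w|\le C$ and $C^{-1}\le\sigma_w\le C$. The fourth central moment of $Y(w)$ given $X$ is at most $C$.
\end{assumption}

\begin{assumption}\label{a:4}
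For some fixed $\delta\in(0,1/6]$, we have $N^\delta\le k\le N^{1-\delta}$ and $1\le M\le N^{1/2-\delta}$.
\end{assumption}

Assumption~\ref{a:2} allows Gaussian covariates with any nonsingular covariance, provided $\E\eta$ is bounded and $\Var\eta$ is bounded above and away from zero. Strict overlap is not required. Assumption~\ref{a:3} imposes no sparsity or index structure, so $\mu_w$ may be a nonlinear function of all $k$ covariates. The range of $M$ includes the fixed values of \citet{AI16} and the diverging values of \citet{HH24}.

The variance found in those papers is
\begin{gather*}
\sigma^2=\Var(\bar\mu_1-\bar\mu_0)+\sum_{w=0,1}\E[\bar\sigma_w^2\Omega_w]-c\T\cI^{-1}c,\qquad\text{where}\\
\Omega_w=\frac1{p_w}+\frac1{2M}\Big(\frac1{p_w}-p_w\Big),\qquad
c=\E\big[(1-p)\Cov(\bar X,\mu_1\mid\eta)+p\Cov(\bar X,\mu_0\mid\eta)\big].
\end{gather*}
We measure the nonlinearity of the design by
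\[
\nu=\sup_{|x|\le\log N}|m(x)|,\qquad m(x)=\E[Z\mid\eta=x].
\]
Thus $\nu=0$ when $\E[X\mid\eta]$ is affine in $\eta$. Assumption~\ref{a:2} always gives $\nu=O(\log N)$.

\begin{theorem}\label{thm:1}
Suppose that Assumptions~\ref{a:1}--\ref{a:4} hold, and put
\[
B_1=-c\T\cI^{-1}\E[f\,(F-\tfrac12)\bar X].
\]
Then $C^{-1}\le\sigma^2\le C$ and $|B_1|\le C\min(1,\nu+N^{-1})$, and the following statements hold.
\begin{enumerate}
\item[(i)] $\hat\tau-\tau=B_1\lambda+\tO(\nu\kappa^{3/2}+\kappa^2)+O_\P(N^{-1/2})$.
\item[(ii)] If $\nu\kappa^{3/2}+\kappa^2\le N^{-1/2-\epsilon}$ for some $\epsilon>0$, then $\sqrt N(\hat\tau-\tau-B_1\lambda)/\sigma\stackrel d\to N(0,1)$.
\end{enumerate}
\end{theorem}

The vector $\lambda\cI^{-1}\E[f(F-\frac12)\bar X]$ is the leading bias of $\hat\theta$; compare \citet{CM91}. Since $c$ is zero in the intercept and $\eta$ coordinates, only a bias in the \emph{direction} of the fitted index affects $\hat\tau$ at order $k/N$.

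\begin{corollary}\label{cor:1}
Suppose that Assumptions~\ref{a:1}--\ref{a:4} hold, that $\nu=\tO(k^{-1/2})$, and that $k\le N^{3/4-\epsilon}$ for some $\epsilon>0$. Then $\sqrt N(\hat\tau-\tau)/\sigma\stackrel d\to N(0,1)$.

The condition on $\nu$ holds in the following case. The covariates are an invertible affine image of a vector $S$ with independent standardized coordinates, whose densities $e^{-V_j}$ satisfy $C^{-1}\le V_j''\le C$. The log-odds is $\eta=\alpha+\gamma u\T S$, with $|u|=1$ and $\max_j|u_j|=\tO(k^{-1/2})$.
\end{corollary}

When $Z$ is Gaussian we can compute the next two terms of the bias.

\begin{theorem}\label{thm:2}
Suppose that Assumptions~\ref{a:1}--\ref{a:4} hold, and that $Z\sim N(0,\Id)$ is independent of $\eta$. Let $\eta$ have a density $g$ that does not depend on $N$. Put $\psi=g'/g$ and $\Gamma=\E[(1-p)\bar\mu_1'+p\bar\mu_0']$. In each display below, $G_N$ denotes a sequence with $G_N\stackrel d\to N(0,1)$.
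\begin{enumerate}
\item[(i)] We have
\[
\hat\tau-\tau=\frac{\sigma G_N}{\sqrt N}+\{B_2+o_\P(1)\}\lambda^2,\qquad B_2=-\Gamma\,\E[fF^\perp\psi]/\bar f .
\]
\item[(ii)] If $\eta\sim N(\alpha,\gamma^2)$, so that $X$ is Gaussian, then
\[
\hat\tau-\tau=\frac{\sigma G_N}{\sqrt N}+\{B_3+o_\P(1)\}\lambda^3,\qquad B_3=-\Gamma\,\E[fF^\perp H_1]/\bar f ,
\]
where $H_1=f\cdot\{2F-1-F^\perp+(\eta-\alpha)/\gamma^2\}$.
\end{enumerate}
\end{theorem}

Suppose that $\mu_0$ and $\mu_1$ depend on $X$ only through $\eta$ and that $M\to\infty$. Then $c=0$, and $\sigma^2$ is asymptotically equal to the efficiency bound of \citet{Ha98}. For Gaussian covariates, the efficiency result of \citet{HH24} thus holds for $k=o(N^{5/6})$.

The cancellation requires both matching and an in-sample fit. Let
\[
\hat\tau^{\rm ipw}=\PN\Big\{\frac{WY}{\hat p}-\frac{(1-W)Y}{1-\hat p}\Big\},
\]
and let $\hat\tau^{\rm split}$ be the matching estimator with $\hat\theta$ computed from an independent sample of size $N$. Part (i) of the next result is essentially due to \citet{SMDW23}, and is included for comparison.

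\begin{proposition}\label{prop:other}
(i) Under Assumptions~\ref{a:1}--\ref{a:4},
\[
\hat\tau^{\rm ipw}-\tau=\lambda\E[F^\perp\{(1-p)\mu_1+p\mu_0\}]+\tO(\kappa^{3/2}+N^{-1/2}).
\]
(ii) Under the assumptions of Theorem~\ref{thm:2}, $\hat\tau^{\rm split}-\tau=\{\Gamma+o_\P(1)\}\lambda+\tO(N^{-1/2})$.
\end{proposition}

We turn to the estimation of $\sigma^2$. Put $Q=\lfloor N^{1/3}\rfloor$. Let $\hat m_w(i)$ be the average outcome of the $Q$ units of arm $w$ whose fitted scores are closest to $\hat p_i$, and let $\hat\varepsilon_i=Y_i-\hat m_{W_i}(i)$. Define
\begin{gather*}
\hat c=\frac1N\sum_i\omega_i|r_i|\hat\varepsilon_i\bar X_i,\qquad \hat\cI=\frac1N\sum_if(t_i)\bar X_i\bar X_i\T,\\
\hat\sigma^2=\frac1N\sum_i\{\hat m_1(i)-\hat m_0(i)-\hat\tau\}^2+\frac1N\sum_i\omega_i^2\hat\varepsilon_i^2-\hat c\T\hat\cI^{-1}\hat c .
\end{gather*}
This statistic is affine invariant, so it can be computed from the original covariates.

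\begin{theorem}\label{thm:var}
Under Assumptions~\ref{a:1}--\ref{a:4}, $\hat\sigma^2-\sigma^2\stackrel\P\to0$.
\end{theorem}

\begin{remark}[Sharpness]\label{rem:sharp}
In the $j$th example below, $B_j$ is a nonzero constant. By the three theorems, the Wald interval based on $(\hat\tau,\hat\sigma)$ then has correct limiting coverage if and only if $k=o(N^{1-1/(2j)})$, within the range of Assumption~\ref{a:4}. Its coverage tends to zero if $k/N^{1-1/(2j)}\to\infty$.

\emph{Exponent $1/2$.} Let the original covariates have density proportional to $\exp\{-|x|^2/2-\epsilon F(x_1)\sin x_2\}$, with $\eta=X_1$ and $\mu_0=\mu_1=X_2$. In these coordinates the only nonzero entry of $c$ is $\E\Var(X_2\mid X_1)$. So $-B_1$ is a positive multiple of the coefficient of $X_2$ in $\Pi F$. This coefficient has the sign of $\E[fF^\circ X_2]$, where $F^\circ$ is the weighted residual of $F$ on $(1,\eta)$. That expectation equals $-\epsilon e^{-1/2}\E[f(F^\circ)^2]+O(\epsilon^2)$. Hence $B_1>0$ for small $\epsilon>0$.

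\emph{Exponent $3/4$.} Let $X$ be Gaussian within each arm, with a common covariance, as in \citet{RT92}. Fix the treated fraction, and fix the Mahalanobis distance between the arms in $(0,2)$, so that Assumption~\ref{a:2} holds. Take $\mu_0=\mu_1=\eta$, which gives $\Gamma=1$. Here $\psi-F$ is affine, so $B_2=-\E[f(F^\perp)^2]/\bar f<0$.

\emph{Exponent $5/6$.} Let $X$ be Gaussian with $\alpha=0$ and any $\gamma>0$, and take $\mu_0=\mu_1=\eta$. By symmetry, $\Pi(F-\frac12)=b_0\eta$ with $b_0>0$. Both of the functions
\[
F^\perp/\eta=(F-\tfrac12)/\eta-b_0,\qquad H_1/\eta=f\cdot\{(F-\tfrac12)/\eta+b_0+\gamma^{-2}\}
\]
are strictly decreasing in $|\eta|$. The first has mean zero under the measure $\eta^2fg\,d\eta$. By Chebyshev's covariance inequality, $B_3<0$. The same argument, with $1/f$ in place of $H_1/\eta$, gives $\E[F^\perp\eta]<0$. So in this example both estimators of Proposition~\ref{prop:other} have a bias of exact order $k/N$.
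\end{remark}

\begin{remark}[Scope]
The exponents concern the estimator $\hat\tau$; they are not minimax lower bounds. Assumption~\ref{a:2} excludes discrete covariates. We do not know whether the exponent $5/6$ extends to independent non-Gaussian covariates.
\end{remark}

\section{Main proofs}\label{sec:main}

Assumptions~\ref{a:1}--\ref{a:4} are in force from now on. We freely restrict attention to events whose probability tends to one. Note that $M/N$, $\sqrt k/N$ and $\kappa N^{-1/2}$ are all at most $N^{-1/2-\delta/2}$.

\subsection{Preliminaries}

Call a density $e^{-U}$ on a Euclidean space \emph{regular} if $C^{-1}\Id\preceq\nabla^2U\preceq C\,\Id$. We use the following standard facts, whose constants do not depend on the dimension \citep{BL76,OV00,BGL14}.
\begin{enumerate}
\item[(F1)] Products, orthogonal marginals, and restrictions to affine subspaces of regular densities are regular.
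\item[(F2)] Under a regular law, $\Var h\le C\E|\nabla h|^2$, and Lipschitz functions are sub-Gaussian about their means. The covariance matrix lies between $C^{-1}\Id$ and $C\,\Id$, and the density is at most $C^{\dim}$.
\item[(F3)] If $\pi$ is regular, then $\cW(\tilde\pi,\pi)\le C\|\nabla\log(\tilde\pi/\pi)\|_{L^2(\tilde\pi)}$, where $\cW$ is the quadratic Wasserstein distance.
\end{enumerate}
By (F2) and the Cauchy--Schwarz inequality, means and covariances of $1$-Lipschitz functions under two regular laws differ by at most $C\cW$.

Define
\[
\phi=\hat\beta/\hat b,\qquad x_i=\eta_i+\phi\T Z_i,\qquad e_i=W_i-F(\eta_i),\qquad \kappa_+=\kappa+N^{-1/2},
\]
so that $t_i=\hat a+\hat bx_i$. For a function $h$ on $\mathbb R$, put
\[
\cR(h)=\frac1N\sum_ir_ih(t_i),\qquad \|h\|_j=\max_{l\le j}\ \sup_{|t|\le\log N}|h^{(l)}(t)| .
\]

\begin{lemma}[The first step]\label{lem:fit}
With probability tending to one, $\hat\theta$ exists and is unique. Moreover:
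\begin{enumerate}
\item[(a)] $|\hat\theta-\theta^*|=O_\P(\sqrt\kappa)$ and $\hat\theta-\theta^*=\cI^{-1}\PN e\bar X+\tO(\kappa)$. The quantities $t_i-\eta_i$, $x_i-\eta_i$ and $Z_i\T\PN[r\nabla_zV(X)]$ are $\tO(\sqrt\kappa)$.
\item[(b)] Let $\Psi(t,X,W)$ be nonrandom. Suppose that $\sup_{|t-\eta|\le1}|\partial_t^j\Psi|$ has $L^n$ norm $\tO(1)$ for all $j\le3$ and all $n$. With $\Psi$ and its derivatives evaluated at $t=\eta$ on the right,
\[
\frac1N\sum_i\Psi(t_i,X_i,W_i)=\PN\Psi+\E[\Psi_t\bar X]\T(\hat\theta-\theta^*)+\lambda\E[e\Psi_t+\tfrac12\Psi_{tt}]+\tO(\kappa^{3/2}+\sqrt k/N).
\]
In particular, let $u$ be a nonrandom unit vector, and let $h$ be nonrandom, with $h,\dots,h'''$ bounded by a fixed polynomial. Then
\begin{align}
u\T(\hat\theta-\theta^*)&=\lambda u\T\cI^{-1}\E[f(F-\tfrac12)\bar X]+\tO(\kappa^{3/2}+N^{-1/2}),\label{eq:mle}\\
\cR(h)&=\PN eh^\perp+\lambda\E[fF^\perp h]+(\|h\|_3+N^{-1})\,\tO(\kappa^{3/2}+\sqrt k/N).\label{eq:cal}
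\end{align}
\item[(c)] $\sup\{|\cR(h)|:\|h\|_2\le1\}=\tO(\kappa_+)$.
\end{enumerate}
\end{lemma}

Let $\cG$ be the $\sigma$-field generated by $(\phi,x,W)$, where $x$ and $W$ now denote the $N$-vectors. The pair $(\hat a,\hat b)$ is the logistic fit of $W$ on $(1,x)$. So $r$, the matches and the weights are $\cG$-measurable. By Lemma~\ref{lem:fit}(a), $|r|^2/N$ and $N^{-1}\sum_if(t_i)$ both equal $\bar f+\tO(\sqrt\kappa)$.

Let $\pi_y$ be the law of $X$ given $\eta=y$. For a parameter $\theta=(a,b,\beta)$ near $\theta^*$, with $\phi=\beta/b$, define the regular density
\[
q_y(z)\propto\exp\big\{-V(y-\phi\T z,z)-\log(1+e^{y-\phi\T z})-F(a+by)\,\phi\T z\big\}.
\]
We identify $z$ with the covariate vector $(y-\phi\T z,z)$. Unless stated otherwise, $\theta=\hat\theta$. Write $q_i=q_{x_i}$, and let $q_i^\xi\propto q_i(z)\exp(r_i\xi\T z)$ for $\xi\in\mathbb R^d$. The corresponding expectations are $\E_i$ and $\E_i^\xi$.

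By (F3), $\cW(\pi_y,\pi_{\tilde y})\le C|y-\tilde y|$. Since $\E Z=0$ and $\E\nabla V=0$, the means of $Z$ and $\nabla V$ under $\pi_y$ are $O(1+|y|)$. The gradient of $\log(\pi_y/q_y)$ is at most $C|\phi\T z|+C|\phi|(1+|\partial_\eta V(y,z)|)$ in norm. Hence (F3) also gives
\begin{equation}\label{eq:W2}
\cW(q_y,q_{\tilde y})\le C|y-\tilde y|,\qquad \cW(q_y,\pi_y)\le C|\phi|(1+|y|),\qquad \cW(q_i^\xi,q_i)\le C|\xi| .
\end{equation}

Let $\bZ$ be the matrix with rows $Z_i\T$. The likelihood equations place it in $\mathcal S_r=\{\bZ:\bZ\T r=0\}$. Put $D=\operatorname{diag}f(t_i)$, and let $\tilde D$ be the matrix of the quadratic form
\[
z\mapsto\min_{a,b}\sum_iD_{ii}(z_i-a-bx_i)^2 .
\]

\begin{lemma}[The covariates given the fit]\label{lem:cond}
On the event that $\hat\theta$ exists and $\hat b>0$, the vector $(\phi,x,W,\bZ)$ has density
\begin{equation}\label{eq:density}
\mathcal D=\hat b^{d}\,|r|^{-d}\det(\bZ\T\tilde D\bZ)\prod_{i=1}^Ne^{-V(\eta_i,Z_i)}\frac{e^{W_i\eta_i}}{1+e^{\eta_i}},\qquad \eta_i=x_i-\phi\T Z_i .
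\end{equation}
The reference measure is Lebesgue in $(\phi,x)$, counting in $W$, and Lebesgue on $\mathcal S_r$ in $\bZ$.

Let $\P^\circ$ be the product of the $q_i$, conditioned on $\mathcal S_r$. The total variation distance between $\P^\circ$ and the law of $\bZ$ given $\cG$ is $O_\P(\sqrt\kappa)$.
\end{lemma}

\begin{lemma}[Marginals under a linear constraint]\label{lem:marg}
Let $Z_1,\dots,Z_n$ be independent, with regular densities $q_i$ on $\mathbb R^d$. Let $r\in\mathbb R^n$ be nonzero, with $\max_ir_i^2\le|r|^2/2$. Let $h$ be the density of $\sum_ir_iZ_i$, fix $y\in\mathbb R^d$, and put $\xi=-\nabla\log h(y)$. Then the law of $Z_i$ given $\sum_jr_jZ_j=y$ is within $\cW$ distance $C\sqrt d\,r_i^2/|r|^2$ of the law proportional to $q_i(z)\exp(r_i\xi\T z)$.
\end{lemma}

Define the imbalance weights $A_{wi}=\ind(W_i=w)\,\omega_i-1$. They satisfy $\sum_i|A_{wi}|\le2N$.

\begin{lemma}[The matching weights]\label{lem:match}
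Put $\Lambda=\exp\{(\log N)^{0.6}\}$ and $L=\lceil M\Lambda\rceil$.
\begin{enumerate}
\item[(a)] With probability tending to one, any $L$ units that are consecutive in the order of the $x_i$ include more than $M$ units of each arm. Consequently $\omega_i=\tO(1)$, and
\[
\sum_i\max_j|x_i-x_j|=\tO(M),
\]
where $j$ ranges over the $M$ nearest neighbors of $i$ in either arm. Also $N^{-1}\sum_iA_{wi}h(x_i)=\tO(M/N)$, uniformly over all $1$-Lipschitz vector-valued $h$.
\item[(b)] For nonrandom measurable $h=h_N$ with $0\le h\le C$,
\[
\frac1N\sum_{i:W_i=w}\omega_i^2h(x_i)-\E[h\,\Omega_w]\stackrel\P\to0 .
\]
\end{enumerate}
\end{lemma}

We record one consequence. We have $r_iA_{1i}=(1+A_{1i})(1-\hat p_i)-r_i$ and $-r_iA_{0i}=(1+A_{0i})\hat p_i+r_i$. Let $h_0,h_1$ be nonrandom, bounded and Lipschitz, possibly vector-valued. Lemmas~\ref{lem:fit}(a) and~\ref{lem:match}(a) give $N^{-1}\sum_ir_ih_w(x_i)=\tO(\sqrt\kappa)$ and
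\begin{equation}\label{eq:rA}
\frac1N\sum_ir_i\{A_{1i}h_1(x_i)-A_{0i}h_0(x_i)\}=\E[(1-p)h_1+ph_0]+\tO(\sqrt\kappa).
\end{equation}
The same holds with $N^{-1}\sum_i\omega_i|r_i|h_{W_i}(x_i)$ on the left.

\subsection{Proof of Theorem \ref{thm:1}}

By Lemma~\ref{lem:cond}, we may suppose that $\bZ$ has law $\P^\circ$ given $\cG$. This changes all probabilities by $o(1)$. Put
\[
\tau(X)=\mu_1(X)-\mu_0(X),\qquad \chi_i=A_{1i}\mu_1-A_{0i}\mu_0,\qquad \varepsilon_i=Y_i-\mu_{W_i}(X_i).
\]
Then
\begin{equation}\label{eq:dec}
\hat\tau-\tau=\PN\{\tau(X)-\tau\}+\frac1N\sum_i\chi_i(X_i)+\frac1N\sum_i(2W_i-1)\omega_i\varepsilon_i .
\end{equation}
Define the conditional bias $\cB=N^{-1}\sum_i\E^\circ\chi_i(X_i)$. Write $c=(0,0,c_Z\T)\T$, and put
\[
\Sigma=\E[f\Cov(Z\mid\eta)],\qquad \zeta=\Sigma^{-1}c_Z,\qquad h=\zeta\T m .
\]
By (F2), $|\zeta|\le C$.

\medskip\noindent\textbf{Step 1: the tilt.}
Lemma~\ref{lem:marg} gives a $\cG$-measurable vector $\xi$ such that the law of $Z_i$ under $\P^\circ$ is within $C\sqrt k/N$ of $q_i^\xi$. Since $\sum_ir_iZ_i=0$,
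\begin{equation}\label{eq:xi}
\Big|\frac1N\sum_ir_i\E_i^\xi Z\Big|\le C\sqrt k/N .
\end{equation}
The derivative of $N^{-1}\sum_ir_i\E_i^\xi Z$ in $\xi$ is $N^{-1}\sum_ir_i^2\Cov_i^\xi(Z)\succeq C^{-1}\Id$. Therefore
\[
|\xi|\le C(|\bar\cR|+\sqrt k/N),\qquad\text{where }\ \bar\cR=\frac1N\sum_ir_i\E_iZ .
\]

Let $m(t;\theta)$ be the mean of $Z$ under $q_{(t-a)/b}$ with parameter $\theta$. Then $\bar\cR=\cR(m(\cdot\,;\hat\theta))$ and $m(\cdot\,;\theta^*)=m$. Consider a directional derivative of $u\T m(t;\theta)$ of any fixed order, with $u$ and all directions of unit length. It is a finite sum of joint cumulants of $u\T Z$ and derivatives of the exponent of $q$. Those derivatives are polynomials in $t$, in linear forms of $z$, in $\partial_\eta V$, and in bounded functions. By (F2) and \eqref{eq:W2}, the directional derivative is thus bounded by a fixed polynomial in $|t|$. This has three consequences.

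First, the interpolation inequality $\|\cdot\|_3\le C_n(\|\cdot\|_0+\|\cdot\|_0^{1-3/n}\|\cdot\|_n^{3/n})$, with $n$ large, gives $\|u\T m\|_3=\tO(\nu+N^{-1})$ uniformly over unit vectors $u$.

Second, $\|u\T\{m(\cdot\,;\hat\theta)-m\}\|_2=\tO(\sqrt\kappa)$ uniformly in $u$. Together with Lemma~\ref{lem:fit}(c), these two bounds give
\begin{equation}\label{eq:xibound}
|\xi|=\tO\big(\kappa_+(\nu+\sqrt\kappa)+\sqrt k/N\big).
\end{equation}
In particular $|\xi|=\tO(\sqrt\kappa)$. By \eqref{eq:W2}, the laws $q_i^{y\xi}$, $0\le y\le1$, and the $i$th marginal of $\P^\circ$ are all within $\tO(\sqrt\kappa)$ of $\pi_{x_i}$.

Third, by Lemma~\ref{lem:fit}(a),
\[
\zeta\T\{m(t;\hat\theta)-m(t)\}=\zeta\T\partial_\theta m(t;\theta^*)\,\cI^{-1}\PN e\bar X+\tO(\kappa)\quad\text{in }\|\cdot\|_2 .
\]
At each $|t|\le\log N$, the first term on the right and its derivatives in $t$ have $L^2$ norm $\tO(N^{-1/2})$. By the one-dimensional Sobolev inequality, its $\|\cdot\|_2$ norm is also $\tO(N^{-1/2})$. So Lemma~\ref{lem:fit}(c) gives
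\begin{equation}\label{eq:zetaR}
\zeta\T\bar\cR=\cR(h)+\tO(\kappa_+^2).
\end{equation}

\medskip\noindent\textbf{Step 2: the conditional bias.}
The function $y\mapsto\int\mu_w\,dq_y$ is Lipschitz by \eqref{eq:W2}. So $N^{-1}\sum_i\E_i\chi_i=\tO(M/N)$ by Lemma~\ref{lem:match}(a), and
\begin{equation}\label{eq:B0}
\cB=\frac1N\sum_i(\E_i^\xi-\E_i)\chi_i+o_\P(N^{-1/2}).
\end{equation}
The functions $y\mapsto\Cov_{\pi_y}(\mu_w,Z)$ and $y\mapsto\Cov_{\pi_y}(Z)\zeta$ are bounded and Lipschitz. By \eqref{eq:rA} and $\Sigma\zeta=c_Z$,
\begin{equation}\label{eq:orth}
\frac1N\sum_ir_i\Cov_{\pi_{x_i}}(g_i,Z)=\tO(\sqrt\kappa)
\end{equation}
holds for $g_i=\chi_i-r_i\zeta\T Z$. It also holds for $g_i=\tau(X)$, and hence for the sum of these two choices. With the first choice,
\[
\frac1N\sum_i(\E_i^\xi-\E_i)g_i=\int_0^1\frac1N\sum_ir_i\Cov_i^{y\xi}(g_i,Z)\T\xi\,dy=\tO(\sqrt\kappa\,|\xi|).
\]
Combining this with \eqref{eq:xi} and \eqref{eq:B0} gives $\cB=-\zeta\T\bar\cR+\tO(\sqrt\kappa|\xi|)+o_\P(N^{-1/2})$. Now \eqref{eq:xibound}, \eqref{eq:zetaR} and \eqref{eq:cal} yield
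\begin{equation}\label{eq:B1}
\cB=-\PN eh^\perp-\lambda\E[fF^\perp h]+\tO(\nu\kappa^{3/2}+\kappa^2)+o_\P(N^{-1/2}).
\end{equation}

To identify the constants, put $\varsigma=\zeta\T\{Z-m(\eta)\}$. Then $\E[\varsigma\mid\eta]=0$ and $\E[f\bar X\varsigma]=c$, so $h^\perp=c\T\cI^{-1}\bar X-\varsigma$. It follows that
\begin{equation}\label{eq:alg}
-\E[fF^\perp h]=-\E[f(F-\tfrac12)h^\perp]=B_1,\qquad \E[f(h^\perp)^2]=\zeta\T\Sigma\zeta-c\T\cI^{-1}c .
\end{equation}
The first identity gives the stated bound on $B_1$.

\medskip\noindent\textbf{Step 3: a conditional central limit theorem.}
Let $g_i$ be $\cG$-measurable functions that satisfy \eqref{eq:orth} and whose gradients and Hessians are $\tO(1)$. Put $S=N^{-1/2}\sum_ig_i(X_i)$. For $y$ in a bounded set, the law $\P_y^\circ\propto e^{yS}\P^\circ$ is the product of the regular laws proportional to $q_i\exp(yg_i/\sqrt N)$, conditioned on $\mathcal S_r$. Lemma~\ref{lem:marg} applies to it, with some vector $\xi(y)$ in place of $\xi$.

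The extra tilt moves each mean by $\tO(N^{-1/2})$. So \eqref{eq:xi}, for both laws, and the lower bound on the derivative give $|\xi(y)-\xi|=\tO(N^{-1/2})$. Interpolate between the two tilts, and replace each covariance by the one under $\pi_{x_i}$. This gives
\begin{align*}
\E_y^\circ S-\E^\circ S&=\frac1{\sqrt N}\sum_i\Cov_{\pi_{x_i}}\Big(g_i,\ \frac{yg_i}{\sqrt N}+r_i\{\xi(y)-\xi\}\T Z\Big)+\tO(\sqrt\kappa)\\
&=\frac yN\sum_i\Var_{\pi_{x_i}}(g_i)+\tO(\sqrt\kappa),
\end{align*}
where the second line uses \eqref{eq:orth}. The left side is the derivative of the cumulant generating function of $S-\E^\circ S$. Hence, given $\cG$, the variable $S-\E^\circ S$ is asymptotically normal with variance $N^{-1}\sum_i\Var_{\pi_{x_i}}(g_i)$.

For $g_i=\tau(X)$, this variance is $v_0+o_\P(1)$, where $v_0=\E\Var\{\tau(X)\mid\eta\}$. Next take
\[
g_i=\tau(X)+\chi_i-r_i\zeta\T Z=(2W_i-1)\omega_i\mu_{W_i}-r_i\zeta\T Z .
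\]
The terms $r_i\zeta\T Z_i$ sum to zero. By Lemma~\ref{lem:match}(b) and \eqref{eq:rA}, the variance is
\[
\sum_w\E[\Var(\mu_w\mid\eta)\,\Omega_w]-\zeta\T\Sigma\zeta+o_\P(1).
\]

Finally, condition on all covariates and treatments. Then $\sqrt N$ times the last term of \eqref{eq:dec} is a sum of independent centered variables. Lyapunov's condition holds because $\omega_i=\tO(1)$. The variance is $N^{-1}\sum_i\omega_i^2\sigma^2_{W_i}(X_i)$. By (F2) under $\P^\circ$, Step 1 and Lemma~\ref{lem:match}(b), it equals $\sum_w\E[\sigma_w^2\Omega_w]+o_\P(1)$.

Put $T=\sqrt N\,\PN\{\tau(X)-\tau\}$. We have shown that, given $\cG$, the variables $T-\E^\circ T$ and $\sqrt N(\hat\tau-\tau-\cB)-\E^\circ T$ are asymptotically centered normal. Their variances are, respectively, $v_0$ and
\[
v_1=\sum_w\E[\bar\sigma_w^2\Omega_w]-\zeta\T\Sigma\zeta,\qquad C^{-1}\le v_1\le C .
\]

\medskip\noindent\textbf{Step 4: conclusion.}
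For any $\cG$-measurable $U$ and any real $y$, conditioning on $\cG$ in both expectations gives
\begin{equation}\label{eq:cf}
\E\exp\big[\mathrm iy\{\sqrt N(\hat\tau-\tau-\cB)+U\}\big]=e^{-y^2(v_1-v_0)/2}\,\E\exp[\mathrm iy(T+U)]+o(1).
\end{equation}
With $U=0$, this shows that $\hat\tau-\tau-\cB=O_\P(N^{-1/2})$. Together with \eqref{eq:B1}, it proves (i).

For (ii), take $U=\sqrt N(\cB-B_1\lambda)$. By \eqref{eq:B1}, $U=-\sqrt N\,\PN eh^\perp+o_\P(1)$. So $T+U$ is, up to $o_\P(1)$, a normalized sum of independent variables with bounded fourth moments. Its variance is $\Var\tau(X)+\E[f(h^\perp)^2]$. By \eqref{eq:alg},
\[
\Var\tau(X)+\E[f(h^\perp)^2]+v_1-v_0=\sigma^2 .
\]
This identity shows that $v_1\le\sigma^2\le C$, and \eqref{eq:cf} proves (ii). \qed

\subsection{Proof of Corollary \ref{cor:1}}

We have $\nu\kappa=\tO(\sqrt k/N)$ and $\kappa^2\le N^{-1/2-2\epsilon}$. So Theorem~\ref{thm:1}(ii) applies, and $B_1\lambda=o(N^{-1/2})$.

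For the second assertion, apply Lemma~\ref{lem:marg} to the coordinates of $S$, with $d=1$, $r=u$ and the constraint $u\T S=y$. The density of $u\T S$ is regular with mean zero, so $|\xi|\le C(1+|y|)$. The tilted law of $S_j$ has mean $u_j\xi+O(u_j^2\xi^2)$, because regular laws on $\mathbb R$ have bounded third cumulants. Hence
\[
\big|\E[S\mid u\T S=y]-\xi u\big|\le C(1+y^2)\Big(\sum_ju_j^4\Big)^{1/2}\le C(1+y^2)\max_j|u_j| .
\]
Since $Z$ is the projection of $S$ onto $u^\perp$, this gives $\nu=\tO(k^{-1/2})$. \qed

\subsection{Proof of Theorem \ref{thm:2}}

Here $m=0$, so $h=0$. Taking $U=0$ in \eqref{eq:cf} gives $\sqrt N(\hat\tau-\tau-\cB)/\sigma\stackrel d\to N(0,1)$. It remains to evaluate $\cB$.

Write $\phi=sv$, with $s>0$ and $|v|=1$. By rotation invariance, $v$ is uniform on the sphere and independent of $(s,x,W)$. The matrix $\cI$ is block diagonal, so Lemma~\ref{lem:fit} gives
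\begin{equation}\label{eq:params}
s^2=\lambda+\tO(\kappa^{3/2}+\sqrt k/N),\qquad \hat a+(\hat b-1)t=\lambda\,\Pi(F-\tfrac12)(t)+\tO(\kappa^{3/2}+N^{-1/2}).
\end{equation}
The second relation holds for both coefficients of the affine function. In particular $s^2/\lambda\stackrel\P\to1$.

By symmetry, $\xi=-\rho\phi$ for a scalar $\rho$ that depends only on $(s,x,W)$. Put $\ell(t)=\log g(t)-\log(1+e^t)$. Under $q_i^\xi$, the component of $Z$ in $v^\perp$ is standard normal. It is independent of $z=v\T Z$, whose density is proportional to
\[
\exp\{-z^2/2+\ell(x_i-sz)-s(\hat p_i+\rho r_i)z\}.
\]
This density has variance $1+O(s^2)$ for every $\rho$.

\medskip\noindent\textbf{Step 1: the value of $\rho$.}
Integration by parts gives $\E_iz=-sH(x_i)$, where
\[
H(x_i)=\E_i\ell'(x_i-sz)+\hat p_i .
\]
Hence $\E_i^\xi z=-s[H(x_i)+\rho r_i\{1+O(s^2)\}]$. By \eqref{eq:xi},
\begin{equation}\label{eq:rho}
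\rho=-\{1+o_\P(1)\}\frac1{N\bar f}\sum_ir_iH(x_i)+O_\P(N^{-1/2}).
\end{equation}

Regard $H(x)-\psi(x)$ as a function of $t=\hat a+\hat bx$ and of $(\hat a,\hat b,s)$. It is smooth, and its derivatives are polynomially bounded in $t$. It is even in $s$. It vanishes at $(\hat a,\hat b,s)=(0,1,0)$, because $\ell'=\psi-F$. Expand it using $\E_iz=-sH$ and $\E_iz^2=1+\tO(s^2)$. In the norm $\|\cdot\|_2$, this gives
\[
H(x)-\psi(x)=f(t)\{\hat a+(\hat b-1)t\}+s^2(\ell''\psi+\tfrac12\ell''')(t)+\tO(\kappa_+^2).
\]
By \eqref{eq:params}, the right side is $\lambda H_0(t)+\tO(\kappa^{3/2}+N^{-1/2})$, where
\[
H_0=f\,\Pi(F-\tfrac12)+\ell''\psi+\tfrac12\ell''' .
\]
Lemma~\ref{lem:fit}(c) and \eqref{eq:cal} now give
\begin{align*}
\frac1N\sum_ir_i(H-\psi)(x_i)&=\lambda^2\E[fF^\perp H_0]+\tO(\kappa^{5/2}+N^{-1/2}),\\
\frac1N\sum_ir_i\psi(x_i)&=\cR(\psi)+\tO(\kappa_+^2)=\lambda\E[fF^\perp\psi]+\tO(\kappa^{3/2}+N^{-1/2}).
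\end{align*}
For general $g$, these relations and \eqref{eq:rho} give
\[
\rho=-\lambda\{\E[fF^\perp\psi]/\bar f+o_\P(1)\}+\tO(N^{-1/2}).
\]

If $g$ is Gaussian, then $\psi$ is affine, and $\sum_ir_i\psi(x_i)=0$ exactly by the likelihood equations. Also $\ell''=-\gamma^{-2}-f$ and $\frac12\ell'''=f(F-\frac12)$, so $H_0-H_1$ is affine. In this case
\[
\rho=-\lambda^2\{\E[fF^\perp H_1]/\bar f+o_\P(1)\}+\tO(N^{-1/2}).
\]

\medskip\noindent\textbf{Step 2: the effect of $\rho$ on the outcomes.}
Let $G$ be standard normal on $v^\perp$, and define $\mu^\circ_w$ by
\[
\E_G\,\mu_w(\eta,zv+G)=\bar\mu_w(\eta)+\mu_w^\circ(\eta,z;v).
\]
We claim that, for fixed $\eta$ and $z$,
\begin{equation}\label{eq:dir}
\E_v\,\mu_w^\circ(\eta,z;v)^2\le C(1+z^4)/k .
\end{equation}
To see this, fix $y$ and put $\mathsf z=yv+G$. Given $\mathsf z$, the vector $v$ is uniform on the unit vectors with $v\T\mathsf z=y$. So
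\[
\E\{v\T\nabla_z\mu_w(\eta,\mathsf z)\}^2\le C\,\E\{y^2/|\mathsf z|^2+1/(d-1)\}\le C(1+y^2)/k .
\]
Integrate in $y$ between $z$ and an independent standard normal $z_0$. Given $v$, the vector $z_0v+G$ is standard normal, and \eqref{eq:dir} follows.

Now
\[
(\E_i^\xi-\E_i)\mu_w=-\rho sr_i\int_0^1\Cov_i^{y\xi}(\bar\mu_w+\mu_w^\circ,\,z)\,dy .
\]
Since $\bar\mu_w'$ is Lipschitz, the covariance of $\bar\mu_w(x_i-sz)$ with $z$ is $-s\bar\mu_w'(x_i)+O(s^2)$. By \eqref{eq:dir}, the absolute covariance of $\mu_w^\circ$ with $z$ has mean $O(k^{-1/2})$ over $v$. Substitute into \eqref{eq:B0}, and use \eqref{eq:rA} with $h_w=\bar\mu_w'$. Since $s/\sqrt k=O_\P(N^{-1/2})$, we obtain
\begin{equation}\label{eq:Bgauss}
\cB=\rho\lambda\{\Gamma+o_\P(1)\}+O_\P(|\rho|N^{-1/2})+o_\P(N^{-1/2}).
\end{equation}
Inserting the two values of $\rho$ from Step 1 proves (i) and (ii). \qed

\subsection{Proof of Proposition \ref{prop:other}}

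(i) Apply Lemma~\ref{lem:fit}(b) to $\Psi=W(1+e^{-t})\mu_1-(1-W)(1+e^t)\mu_0$. Put $\mu_*=(1-p)\mu_1+p\mu_0$. Direct calculation gives
\[
\E\Psi=\tau,\qquad \E[\Psi_t\bar X]=-\E[\mu_*\bar X],\qquad \E[e\Psi_t+\tfrac12\Psi_{tt}]=\E[\mu_*(F-\tfrac12)].
\]
By \eqref{eq:mle}, the terms of order $\lambda$ sum to $\lambda\E[\mu_*F^\perp]$. The errors $\varepsilon_i$ contribute $\tO(N^{-1/2})$.

(ii) Define $\phi$, $x_i$ and $r_i$ from the external fit, and condition on that fit. Given $x$, the treatments are independent, and each arm has probability at least $e^{-C\sqrt{\log N}}$. So Lemma~\ref{lem:match}(a) follows from Chernoff's bound, and \eqref{eq:rA} holds. Given $(x,W)$, the $Z_i$ are independent with laws $q_i^\xi$, where $\xi=-\phi$. Thus \eqref{eq:B0} holds, and the derivation of \eqref{eq:Bgauss} applies with $\rho=1$. The remaining terms of \eqref{eq:dec} are $\tO(N^{-1/2})$, by independence and $\omega_i=\tO(1)$. \qed

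\subsection{Proof of Theorem \ref{thm:var}}

We again work under $\P^\circ$. Given $\cG$, the average $\hat m_w(i)$ has variance $O(1/Q)$ by (F2). By Step 1 of the proof of Theorem~\ref{thm:1}, its mean is within $\tO(\sqrt\kappa)$ of the average of $\bar\mu_w(x_j)$ over the $Q$ neighbors. Lemma~\ref{lem:match}(a), with $Q$ in place of $M$, therefore gives
\[
\frac1N\sum_i\{\hat m_w(i)-\bar\mu_w(x_i)\}^2=\tO(Q^{-1}+\kappa).
\]
Since $\hat\tau$ is consistent, the first term of $\hat\sigma^2$ is $\Var(\bar\mu_1-\bar\mu_0)+o_\P(1)$.

We have $\omega_i=\tO(1)$, and the design matrix has operator norm $O_\P(\sqrt N)$. So in the other two terms we may replace $\hat\varepsilon_i$ by $\varepsilon_i^\circ=Y_i-\bar\mu_{W_i}(x_i)$.

Given $\cG$, the sum $N^{-1}\sum_i\omega_i^2(\varepsilon_i^\circ)^2$ has variance $\tO(N^{-1})$, by (F2) and the fourth moment bound. Its mean is $N^{-1}\sum_i\omega_i^2\bar\sigma_{W_i}^2(x_i)+\tO(\sqrt\kappa)$. By Lemma~\ref{lem:match}(b), the sum equals $\sum_w\E[\bar\sigma_w^2\Omega_w]+o_\P(1)$.

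By (F2), the conditional variances of the coordinates of $N^{-1}\sum_i\omega_i|r_i|\varepsilon_i^\circ\bar X_i$ add up to at most
\[
\frac C{N^2}\sum_i\omega_i^2\,\E^\circ\{|\bar X_i|^2+k(\varepsilon_i^\circ)^2\}=\tO(\kappa).
\]
The conditional mean of this vector is within $\tO(\sqrt\kappa)$ of $N^{-1}\sum_i\omega_i|r_i|\Cov_{\pi_{x_i}}(\bar X,\mu_{W_i})$, and hence of $c$ by \eqref{eq:rA}. Thus $|\hat c-c|\stackrel\P\to0$. Finally, $\|\hat\cI-\cI\|_{\rm op}=\tO(\sqrt\kappa)$ by Lemma~\ref{lem:fit}(a) and \eqref{eq:cov} below. \qed

\section{Proofs of the lemmas in Section \ref{sec:main}}

\begin{proof}[Proof of Lemma \ref{lem:fit}]
By (F2), the vectors $\bar X$ and $\nabla V(X)$ are sub-Gaussian with bounded constants. The eigenvalues of $\E\bar X\bar X\T$ and of $\cI$ lie in $[C^{-1},C]$. The usual net arguments \citep[Chapter 4]{Ve18} show that, with probability tending to one,
\begin{equation}\label{eq:basic}
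\begin{gathered}
\max_i|\eta_i|\le C\sqrt{\log N},\qquad \max_i\{|\bar X_i|+|\nabla V(X_i)|\}\le C\sqrt k,\\
|\PN e\bar X|+|\PN e\nabla V|\le C\sqrt\kappa,\qquad \|\PN\bar X\bar X\T\|_{\rm op}+\|\PN\nabla V\nabla V\T\|_{\rm op}\le C .
\end{gathered}
\end{equation}
If a weight $\varphi(X,W)$ has all moments $\tO(1)$, then truncating it at $N^\epsilon$ gives, in the same way,
\begin{equation}\label{eq:cov}
\|(\PN-\E)\varphi\bar X\bar X\T\|_{\rm op}=\tO(\sqrt\kappa).
\end{equation}

(a) Let $|u|=1$ and $|\theta-\theta^*|\le1$. By the Paley--Zygmund inequality, the event $\{|\bar X\T u|\ge C^{-1},\,|\bar X\T\theta|\le C\}$ has probability at least $C^{-1}$. These events form a class of VC dimension $O(k)$, so their frequencies converge uniformly. Hence the Hessian of the negative log-likelihood is at least $(N/C)\Id$ on the unit ball about $\theta^*$. This remains true when any one observation is deleted.

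By concavity and \eqref{eq:basic}, $\hat\theta$ and all the leave-one-out fits $\hat\theta^{(i)}$ exist and lie within $C\sqrt\kappa$ of $\theta^*$. Moreover $|\hat\theta-\hat\theta^{(i)}|\le C\sqrt k/N$, so $|\bar X_i\T(\hat\theta-\hat\theta^{(i)})|\le C\kappa$. Since $X_i$ is independent of $\hat\theta^{(i)}$, sub-Gaussian tails and a union bound give $t_i-\eta_i=\tO(\sqrt\kappa)$. In the same way $\phi\T Z_i=\tO(\sqrt\kappa)$.

By \eqref{eq:basic}, the vector $\PN r\nabla_zV$ has norm at most $C\sqrt\kappa$. It changes by at most $C\sqrt k/N$ when unit $i$ is deleted and the model is refitted. So the same argument bounds its inner product with $Z_i$.

Finally, $r_i=e_i-f(\eta_i)\bar X_i\T(\hat\theta-\theta^*)+\tO(\kappa)$. Insert this into $\PN r\bar X=0$, and use \eqref{eq:basic} and \eqref{eq:cov}. This gives the expansion of $\hat\theta$.

(b) Put $\Delta=\cI^{-1}\PN e\bar X$. By Taylor's formula, part (a) and \eqref{eq:cov}, the left side equals
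\[
\PN\Psi+\E[\Psi_t\bar X]\T(\hat\theta-\theta^*)+\{(\PN-\E)\Psi_t\bar X\}\T\Delta+\tfrac12\Delta\T\E[\Psi_{tt}\bar X\bar X\T]\Delta+\tO(\kappa^{3/2}).
\]
Each of the third and fourth terms has the form $N^{-2}\sum_{i,j}a_i\T b_j$. Here the pairs $(a_i,b_i)$ are independent and centered, with covariance matrices of operator norm $\tO(1)$. The off-diagonal part has standard deviation $\tO(\sqrt k/N)$, and the diagonal part has standard deviation $\tO(kN^{-3/2})$. The two means add up to
\[
N^{-1}\E\big[(e\Psi_t+\tfrac12\Psi_{tt})\,\bar X\T\cI^{-1}\bar X\big].
\]
By (F2), $\Var(\bar X\T\cI^{-1}\bar X)\le Ck$. Also $\E[f\bar X\T\cI^{-1}\bar X]=k+1$. So $\bar X\T\cI^{-1}\bar X$ is within $C\sqrt k$ of $k/\bar f$ in $L^2$, which proves the expansion.

For \eqref{eq:mle}, take $\Psi=\{W-F(t)\}u\T\cI^{-1}\bar X$. The left side is then zero, and $-f'/2=f(F-\frac12)$. For \eqref{eq:cal}, take $\Psi=\{W-F(t)\}\{h(t)-(\Pi h)(X)\}$, divided by $\|h\|_3+N^{-1}$. The moment condition holds because $\P(|\eta|>\log N-1)$ is smaller than any power of $N$. Before the division, the left side is $\cR(h)$, and
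\[
\E[\Psi_t\bar X]=0,\qquad \E[e\Psi_t+\tfrac12\Psi_{tt}]=\E[f(F-\tfrac12)h^\perp]=\E[fF^\perp h].
\]

(c) Uniformly over $\|h\|_2\le1$,
\[
\cR(h)=\PN eh(\eta)+\PN\big[\{eh'(\eta)-f(\eta)h(\eta)\}\bar X\big]\T(\hat\theta-\theta^*)+\tO(\kappa).
\]
Write $h(\eta)=h(-\log N)+\int_{-\log N}^{\log N}h'(y)\ind(\eta>y)\,dy$, and similarly for $h'$. It then suffices to bound the absolute values of
\[
\PN e\ind(\eta>y),\qquad \{\PN e\bar X\ind(\eta>y)\}\T(\hat\theta-\theta^*),\qquad \{\PN f\bar X\ind(\eta>y)\}\T(\hat\theta-\theta^*),
\]
both at $y=-\log N$ and after integration over $|y|\le\log N$. First-moment bounds at each $y$ are enough for this. The first quantity has $L^2$ norm at most $N^{-1/2}$. The centered vector averages have $L^2$ norm $O(\sqrt\kappa)$, so they contribute $\tO(\kappa)$. What remains is $u_y\T(\hat\theta-\theta^*)=u_y\T\Delta+\tO(\kappa)$, where $u_y=\E[f\bar X\ind(\eta>y)]$ is bounded. The term $u_y\T\Delta$ has $L^2$ norm $O(N^{-1/2})$.
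\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cond}]
Fix $W$, and treat $\phi$ as a free variable. Given $(\phi,\eta,\bZ)$, put $x=\eta+\bZ\phi$. Let $\hat a,\hat b,r,\tilde D$ come from the logistic regression of $W$ on $(1,x)$, and put $S=\bZ\T r$. For a design of full rank with $\hat b>0$, the vector $\phi$ is the fitted direction if and only if $S=0$. So the data correspond one-to-one to the points of $\{S=0\}$, apart from null sets.

At such a point, differentiate the equations $\sum_ir_i=\sum_ir_ix_i=0$ in $\phi$, and use $\bZ\T r=0$. This gives $\partial r/\partial\phi=-\hat b\tilde D\bZ$, and hence $\partial S/\partial\phi=-\hat b\,\bZ\T\tilde D\bZ$.

Near this point we have two coordinate systems on the space of $(\phi,\eta,\bZ)$. The first is $(\eta,\bZ,S)$, with Jacobian $\hat b^d\det(\bZ\T\tilde D\bZ)$. The second is $(\phi,x,Z_1,\dots,Z_{N-1},S)$, with Jacobian $|r_N|^d\ne0$. Therefore, on $\{S=0\}$,
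\[
d\eta\,d\bZ=\hat b^d\det(\bZ\T\tilde D\bZ)\,|r_N|^{-d}\,d\phi\,dx\,dZ_1\cdots dZ_{N-1}.
\]
Lebesgue measure on $\mathcal S_r$ is $(|r|/|r_N|)^d\,dZ_1\cdots dZ_{N-1}$. This proves \eqref{eq:density}.

On $\mathcal S_r$ we have $\sum_iW_i\phi\T Z_i=\sum_i\hat p_i\phi\T Z_i$. So the law of $\bZ$ given $\cG$ has density $J/\E^\circ J$ with respect to $\P^\circ$, where $J=\det(\bZ\T\tilde D\bZ)$. Let $J_j$ be the same determinant with column $j$ of $\bZ$ deleted. Since $0\preceq\tilde D\preceq\Id$,
\[
|\nabla\sqrt J|^2\le J\tr(\bZ\T\tilde D\bZ)^{-1}=\sum_jJ_j .
\]
By the Schur complement formula, $J=J_j\,\mathbf z_j\T\tilde D_j\mathbf z_j$, where $\mathbf z_j$ is column $j$. The matrix $\tilde D_j$ depends only on the other columns. It satisfies $0\preceq\tilde D_j\preceq D$, and $D-\tilde D_j$ has rank at most $k$.

Given the other columns, $\mathbf z_j$ has a regular law on $r^\perp$. By the covariance lower bound in (F2),
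\[
\E^\circ J\ge C^{-1}(\tr D-k-1)\,\E^\circ J_j\ge C^{-1}N\,\E^\circ J_j .
\]
The Poincar\'e inequality for $\P^\circ$ now gives $\Var^\circ\sqrt J\le C\kappa\,\E^\circ J$. Hence $\E^\circ|J/\E^\circ J-1|\le C\sqrt\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:marg}]
Let $h_i$ be the density of $\sum_{j\ne i}r_jZ_j$. By (F1) and rescaling, $\|\nabla^2\log h_i\|_{\rm op}\le C/|r|^2$. The conditional density of $Z_i$ is $\tilde q_i(z)=q_i(z)h_i(y-r_iz)/h(y)$, and it is regular by (F1).

Differentiating $h(y)=\int q_i(z)h_i(y-r_iz)\,dz$ shows that $\nabla\log h_i(y-r_iz)$ has mean $-\xi$ under $\tilde q_i$. The gradient of the log-ratio of $\tilde q_i$ to the tilted law is
\[
-r_i\{\nabla\log h_i(y-r_iz)+\xi\}.
\]
This vector has mean zero under $\tilde q_i$, and its Lipschitz constant is at most $Cr_i^2/|r|^2$. By (F2), its $L^2(\tilde q_i)$ norm is at most $C\sqrt d\,r_i^2/|r|^2$. Now apply (F3).
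\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:match}]
Let $\mathcal E$ be the set of configurations $(x,W)$, with distinct $x_i$, that have the block property stated in (a). Let $\mathcal A$ be the event on which the following all hold:
\begin{itemize}
\item the bounds in \eqref{eq:basic} and Lemma~\ref{lem:fit}(a), and the Hessian bound from its proof;
\item $|r|^2\ge N/C$ and $\max_i|\partial_\eta V(X_i)|\le\log N$;
\item $|\sum_{i\in S}\pm Z_i|^2\le CL(k+L\log N)$, for all sets $S$ of at most $L$ units and all signs.
\end{itemize}
The last bound follows from sub-Gaussian tails and a union bound. We replace the $\tO(1)$ factors in these bounds by one nonrandom sequence $N^{o(1)}$, chosen so that $\P(\mathcal A)\to1$. All estimates on $\mathcal A$ below are then nonrandom. Note that $\max_i|x_i|\le C\sqrt{\log N}$ on $\mathcal A$.

\medskip\noindent\textbf{Part (a).}
Take a point $(\phi,x,W,\bZ)\in\mathcal A$ and a set $S$ of $L$ units. Let $W^*$ agree with $W$ outside $S$. We construct $\bZ^*$ so that $(\phi,x,W^*,\bZ^*)$ has nearly the same density, apart from the Bernoulli factors on $S$.

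The Hessian of the regression on $(1,x)$ is at least $(N/C)\Id$ within distance $1/\log N$ of $(\hat a,\hat b)$. Replacing $W$ by $W^*$ changes its score by $\tO(L)$. So the new fit exists and is within $\tO(L/N)$ of the old one. In particular, $\sum_i|r_i^*-r_i|=\tO(L)$, and each $D_{ii}$ changes by a factor $\exp\tO(L/N)$. Define
\[
\bZ^*=\bZ-r\Delta\T,\qquad \Delta=\frac{\bZ\T(r^*-r)}{r\T r^*}.
\]
Then $\bZ^*\in\mathcal S_{r^*}$, and $\bZ$ is the orthogonal projection of $\bZ^*$ onto $\mathcal S_r$. So the linear map $\bZ\mapsto\bZ^*$ is injective and does not decrease volume. By the last bound defining $\mathcal A$, and since $\|\bZ\|_{\rm op}\le C\sqrt N$,
\[
N|\Delta|^2=L\,\tO(\kappa+L/N)=L\,\tO(\sqrt\kappa).
\]

We compare the factors of \eqref{eq:density} in turn.
\begin{itemize}
\item The factor $(\hat b/|r|)^d$ changes by $\exp\tO(\kappa L)$.
\item Replacing $\tilde D$ by $\tilde D^*$ changes the determinant by $\exp\tO(\kappa L)$, by the variational definition of $\tilde D$.
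\item The matrix $\bZ\T\tilde D\bZ$ is a Schur complement of the Hessian, so it is at least $(N/C)\Id$. The rank-one change from $\bZ$ to $\bZ^*$ therefore multiplies the determinant by at least $(1-C|\Delta|)^2\ge1/2$.
\item Row $i$ of the covariates moves by $-r_i(-\phi\T\Delta,\Delta)$. With the old treatments, the logarithm of the product changes by
\[
N\Delta\T\PN[r\nabla_zV]+\tO(N)\,\phi\T\Delta+O(N|\Delta|^2).
\]
Expand $\Delta$ as $\sum_i(r_i^*-r_i)Z_i/(r\T r^*)$, and use the bounds on $Z_i\T\PN[r\nabla_zV]$ and $\phi\T Z_i$ in Lemma~\ref{lem:fit}(a). The change is $L\,\tO(\sqrt\kappa)$.
\item Changing the treatments then adds $\sum_{i\in S}(W_i^*-W_i)x_i+L\,\tO(\sqrt\kappa)$ to that logarithm.
\end{itemize}
Let $b_S(W)=\prod_{i\in S}F(x_i)^{W_i}\{1-F(x_i)\}^{1-W_i}$. Since $\sqrt\kappa\le N^{-\delta/2}$, we have shown that
\[
b_S(W^*)\,\mathcal D(\phi,x,W,\bZ)\le2\exp(LN^{-\delta/3})\,b_S(W)\,\mathcal D(\phi,x,W^*,\bZ^*).
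\]

Let $S$ be the block of $L$ consecutive units starting at a given rank; it depends only on $x$. Call $W$ \emph{bad} if it has at most $M$ units of some arm in $S$. Integrate the last inequality over the $\bZ$ that lie in $\mathcal A$. Then sum over the values of $W^*$ on $S$ and over the bad $W$, and integrate over $(\phi,x)$. The density $\mathcal D$ has total mass at most one. So the probability that $\mathcal A$ occurs and $W$ is bad is at most $2\exp(LN^{-\delta/3})$ times the largest $b_S$-probability of being bad.

Each Bernoulli probability in $b_S$ is at least $p_*=e^{-C\sqrt{\log N}}$, and $M\le Lp_*/2$. By Chernoff's bound and a union over the blocks,
\[
\P(\mathcal A\cap\mathcal E^c)\le4N\exp\{-L(p_*/8-N^{-\delta/3})\}\to0 .
\]

On $\mathcal E$, every unit is within $L$ ranks of each of its $M$ nearest neighbors in either arm. So $K_M(i)\le2L$, and $\sum_i\max_j|x_i-x_j|$ is at most $2L$ times the range of $x$. The last assertion of (a) follows from
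\[
\sum_iA_{wi}h(x_i)=\sum_{i:W_i\ne w}\frac1M\sum_{j\in\mathcal J_M(i)}\{h(x_j)-h(x_i)\}.
\]

\medskip\noindent\textbf{Part (b).}
We treat $w=1$; the other case is symmetric. Let $\P_0$ be the law of $N$ independent copies of $(\eta,W)$, regarded as a law for $(x,W)$. Chernoff's bound gives $\P_0(\mathcal E^c)\le N^{-10}$ for large $N$. The plan is to prove exponential concentration under $\P_0$ and transfer it to $\P$.

\emph{Transfer.} On $\mathcal A$, the factors in front of the product in \eqref{eq:density} are at most $(CN)^d$. Replacing each $\eta_i$ by $x_i$ changes the product by a factor $\exp\tO(N\sqrt\kappa)$. After this replacement, the product is the $\P_0$-density of $(x,W)$ times $\prod_i\pi_{x_i}(Z_i)$. The integral of the latter over $\mathcal S_r$ is the density of $\bZ\T r/|r|$ at zero, which is at most $C^d$ by (F1) and (F2). Integrating over $|\phi|\le1$, we obtain, for every measurable set $\mathcal C$,
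\begin{equation}\label{eq:dom}
\P\{\mathcal A,\ (x,W)\in\mathcal C\}\le\exp(N^{1-\delta/3})\,\P_0(\mathcal C).
\end{equation}

\emph{An auxiliary statistic.} For a treated unit $j$, let $x_j^-$ and $x_j^+$ be the positions of the $M$th treated units to its left and right. Use $\mp\infty$ if these do not exist. For $\vartheta\in[1/3,2/3]$, let $K^\vartheta(j)$ be the number of controls in the interval
\[
[\,x_j-\vartheta(x_j-x_j^-),\ x_j+\vartheta(x_j^+-x_j)\,].
\]
For matching on $x$, the number of times $j$ is used is $K^{1/2}(j)$. With $R=(\log N)^{0.4}$, define
\[
T_\vartheta=\sum_{j:W_j=1}\{1+K^\vartheta(j)/M\}^2\,h(x_j)\,\ind(|x_j|\le R).
\]

\emph{Its mean under $\P_0$.} The calculation follows \citet{AI16}. Condition on $W_j=1$ and $x_j=y$, where $|y|\le R$. The density of $\eta$ is regular, so the density of each arm near $y$ is at least $N^{-o(1)}$. Hence $x_j^+-x_j^-\le N^{-1/2}$, except with probability $O(N^{-10})$. On such an interval both densities are constant up to a factor $1+o(1)$.

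Outside this exceptional event, the treated mass of $(x_j^-,x_j^+)$ is a sum of $2M$ uniform spacings, with law $\operatorname{Beta}(2M,N-2M)$. Given the treated units, $K^\vartheta(j)$ is binomial. The odds of being a control at $y$ are $e^{-y}$. So, uniformly in $y$,
\[
\E_0K^\vartheta(j)\sim2\vartheta Me^{-y},\qquad \E_0\big[K^\vartheta(j)\{K^\vartheta(j)-1\}\big]\sim\vartheta^2e^{-2y}\,2M(2M+1).
\]
Therefore
\begin{equation}\label{eq:meanT}
\frac{\E_0T_\vartheta}N=\E\Big[hp\Big\{1+2\vartheta e^{-\eta}\Big(2+\frac1M\Big)+4\vartheta^2e^{-2\eta}\Big(1+\frac1{2M}\Big)\Big\}\Big]+o(1).
\end{equation}
The expectation on the right is Lipschitz in $\vartheta$, uniformly in $N$. At $\vartheta=1/2$ it equals $\E[h\Omega_1]$.

\emph{Concentration.} Take two configurations in $\mathcal E$ that differ in $n$ units. We bound the number of treated--control pairs that are counted in one configuration but not in the other. At most $CLn$ such pairs involve a changed unit.

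Now fix an unchanged control $i$, and consider unchanged treated units $j$ to its left. The pair is counted if and only if the open interval from $x_j$ to $x_j+(x_i-x_j)/\vartheta$ contains fewer than $M$ treated units. These intervals increase as $j$ moves left. Suppose that $l\ge1$ of these pairs are counted in the first configuration but not in the second. The interval of the nearest such $j$ then contains at most $M-l$ treated units in the first configuration, and at least $M$ in the second. So it contains at least $l$ changed points. Each of them is separated from $x_i$ by fewer than $M$ treated units of the first configuration. A given point has this property for at most $2L$ controls $i$.

The other side, and the other order of the two configurations, are handled in the same way. So $\sum_j|K^\vartheta(j)-K^{\vartheta*}(j)|\le CLn$, where the star denotes the second configuration and both counts are zero for controls. Since $K^\vartheta\le2L$ on $\mathcal E$, the statistic $T_\vartheta$ is $C\Lambda^2$-Lipschitz on $\mathcal E$ for the Hamming distance.

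Extend $T_\vartheta$ from $\mathcal E$ to all configurations, with the same Lipschitz constant and with values in $[0,CN\Lambda^2]$. This changes its $\P_0$-mean by $o(1)$. McDiarmid's inequality gives, for each $\epsilon>0$ and large $N$,
\[
\P_0\{\mathcal E,\ |T_\vartheta-\E_0T_\vartheta|>\epsilon N\}\le2\exp\{-\epsilon^2N/(C\Lambda^4)\}.
\]
By \eqref{eq:dom} and part (a), $(T_\vartheta-\E_0T_\vartheta)/N\to0$ in $\P$-probability.

\emph{Return to the actual weights.} Suppose that $x_j^+-x_j^-\le N^{-1/4}$. On this interval, the derivative of $y\mapsto F(\hat a+\hat by)$ varies by a factor $1+o(1)$. Hence, for fixed $\epsilon>0$ and large $N$,
\[
K^{1/2-\epsilon}(j)\le K_M(j)\le K^{1/2+\epsilon}(j).
\]
The finite lengths $x_j^+-x_j^-$ sum to at most $2M$ times the range of $x$. So only $\tO(MN^{1/4})$ treated units violate the length condition. Only $O_\P(Ne^{-R^2/C})$ units have $|x_j|>R$. Each exceptional unit contributes at most $C\Lambda^2$, and $\Lambda^2e^{-R^2/C}\to0$. Thus the sum in (b) lies between $T_{1/2-\epsilon}/N-o_\P(1)$ and $T_{1/2+\epsilon}/N+o_\P(1)$. Letting $\epsilon\downarrow0$ in \eqref{eq:meanT} completes the proof.
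\end{proof}

\end{document}
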